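\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\title{Smith's conjecture on longest cycles holds asymptotically}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A conjecture attributed to Smith (1984) asserts that any two longest cycles in a $k$-connected graph have at least $k$ common vertices. We prove that they have at least $(1-o(1))k$ common vertices, where the error term depends on $k$ only. This is asymptotically best possible, and improves the bound $k/600$ of Ma, Ning and Zhao. We obtain the same bound for two longest paths, and for a longest path and a longest cycle, so conjectures of Hippchen and Zhan also hold asymptotically. Our main tool allows one to move an end of a path to a prescribed set while keeping almost all the vertices that are well connected to this set.
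\end{abstract}

\section{Introduction}

Two longest paths in a connected graph always meet, and so do two longest cycles in a $2$-connected graph. Much of the work on longest paths and cycles starts from these facts, including the bounds of Norin, Steiner, Thomass\'e and Wollan~\cite{NSTW} on sets hitting all of them. The central question about the size of such intersections is a conjecture of Smith, recorded by Gr\"otschel~\cite{Gr}: for $k\ge2$, any two longest cycles in a $k$-connected graph share at least $k$ vertices. The graph $K_{k,2k}$ shows that one cannot ask for more. Hippchen~\cite{Hi} conjectured the same for two longest paths, and Zhan~\cite{Zh} for a longest path and a longest cycle.

Smith's conjecture is known for $k\le8$~\cite{Gr,ST}, and when $k$ is a large enough fraction of the order of the graph~\cite{GV}. In general, Burr and Zamfirescu obtained the lower bound $\sqrt k-1$ (see~\cite{CFG}). The exponent was raised to $3/5$ by Chen, Faudree and Gould~\cite{CFG}, to $5/8$ by Groenland et al.~\cite{GLSTY}, to $2/3$ by Ma and Zhao~\cite{MZ1}, and to $8/11$ by Chen~\cite{Ch}. Recently Ma, Ning and Zhao~\cite{MNZ} proved the linear bound $k/600$. We determine the answer up to lower order terms.

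\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $k_0$ with the following property. If $k\ge k_0$ and $C$ is a longest cycle in a $k$-connected graph, then every path or cycle with at least $|C|$ vertices contains at least $(1-\eps)k$ vertices of $C$.
\end{theorem}

\begin{corollary}\label{cor:main}
In a $k$-connected graph, each of the following pairs has at least $(1-o(1))k$ common vertices as $k\to\infty$: two longest cycles, a longest path and a longest cycle, and two longest paths.
\end{corollary}

Our $k_0$ is very large, and the exact conjectures remain open.

Put $\gamma=|C|/k$. If another longest cycle meets $C$ in too few vertices, then many of its segments outside $C$ are longer than $\gamma$. On the other hand, $k$ attachments cut $C$ into arcs of average length $\gamma$. So we want to replace arcs by segments, and this requires moving the ends of a segment. Bondy and Locke~\cite{BL}, Locke~\cite{Lo} and Ma, Ning and Zhao~\cite{MNZ} developed reroutings that keep a fixed proportion of a path, and the comparison of arcs with segments also underlies~\cite{MNZ}. An asymptotically sharp bound requires keeping almost everything, which is achieved by Lemma~\ref{lem:reroute}. Its proof uses P\'osa's rotations~\cite{Po}, in the manner of H\"aggkvist and Thomassen~\cite{HT}. It also merges cycles along two paths with nearby ends, a device used for instance in~\cite{SV,MZ2}.

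\paragraph*{Organization.} Section~\ref{sec:aux} collects our tools. The proof of the main one, Lemma~\ref{lem:reroute}, occupies Section~\ref{sec:reroute}. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are proved in Section~\ref{sec:main}.

\paragraph*{Notation and Terminology.}Graphs are finite and simple, and $|Q|$ is the number of edges of a path or cycle $Q$. For a vertex set $X$, we write $N(X)$ for the set of its neighbours outside $X$, and $N[X]=X\cup N(X)$. For $x\notin T$, an \emph{$m$-fan} from $x$ to $T$ consists of $m$ paths from $x$ to $T$ which pairwise share only $x$ and have no inner vertex in $T$. By Menger's theorem, it exists unless fewer than $m$ vertices other than $x$ meet all $x$-$T$-paths. When a cycle $C$ is fixed, fans to subsets of $C$ have no inner vertex on $C$. An \emph{ear} of $C$ is a path with distinct ends on $C$ and nonempty interior outside $C$.

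\section{Auxiliary statements}\label{sec:aux}

We start with a standard uncrossing argument. For vertex sets $K\subseteq Y$, a \emph{core} of $(K,Y)$ is a set $X$ with $K\subseteq X\subseteq Y$ that minimizes $|N(X)|$ and, subject to this, $|X|$. Every component of the graph induced by a core meets $K$.

\begin{lemma}\label{lem:core}
If $K\cap N[Y']=K'\cap N[Y]=\emptyset$, then any core $X$ of $(K,Y)$ is disjoint from any core $X'$ of $(K',Y')$.
\end{lemma}
\begin{proof}
Let $X_1=X\setminus N[X']\supseteq K$ and $X_1'=X'\setminus N[X]\supseteq K'$. We have $N(X_1)\subseteq (N(X)\setminus X')\cup(N(X')\cap X)$, and symmetrically for $X_1'$. Hence $|N(X_1)|+|N(X_1')|\le|N(X)|+|N(X')|$. The choice of $X$ and $X'$ now forces $X_1=X$.
\end{proof}

Call a vertex $x$ of a path $P$ in a graph $H$ \emph{strong} if $P-x$ has two components and $H-x$ contains two disjoint paths between them. Otherwise call it \emph{weak}. The following variant of the Bondy--Locke theorem is the only recent result we use.

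\begin{theorem}[{\cite[Lemma 4.3]{MNZ}}]\label{thm:amp}
If all vertices of a nontrivial subpath $Q$ of $P$ are strong, then some cycle of $H$ contains at least $|Q|/6$ edges of $Q$.
\end{theorem}

Subdividing an edge of $Q$ preserves the hypothesis. Given $U\subseteq V(Q)$, we may thus subdivide many times each edge of $Q$ that follows a vertex of $U$. This shows that some cycle contains at least $(|U|-1)/6$ vertices of $U$.

The next lemma says that few vertices of a path outside a longest cycle can have their fans concentrated on a small part of the cycle.

\begin{lemma}\label{lem:spread}
Let $b\ge1$ and $d\ge12$ be integers. Let $C$ be a longest cycle in a graph $G$, and let $P$ be an $n$-vertex path in $G-V(C)$. Let $\cJ$ be a family of disjoint subpaths of $C$ of total length $\Lambda$. Then at most
\[2n/b+4+(20b+332)\Lambda/d\]
vertices of $P$ have a $(|\cJ|+d)$-fan to $\bigcup\cJ$.
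\end{lemma}
\begin{proof}
Let $U$ be the set of these vertices, and let $H$ be the component of $G-V(C)$ containing $P$. Let $q_0$ be an end of $P$. Let $q_{j+1}$ be the first weak vertex at distance at least $b$ after $q_j$ on $P$, or the other end of $P$ if there is none. For each $j$ choose a set $S_j\ni q_j$ of at most two vertices that meets all paths of $H$ between the parts of $P$ before and after $q_j$.

Let $P_j$ be the part of $P$ strictly between $q_j$ and $q_{j+1}$. Put $K_j=V(P_j)\setminus\bigcup_iS_i$ and $U_j=U\cap K_j$. The sets $K_j$ cover all but at most $2n/b+4$ vertices of $P$. Let $Y_j$ be the set of vertices reachable from $K_j$ in $H-(S_j\cup S_{j+1})$, and let $X_j$ be a core of $(K_j,Y_j)$ in $H$. Then $X_j\cap V(P)\subseteq V(P_j)$ and $|N_H(X_j)|\le4$. By Lemma~\ref{lem:core}, the sets $X_j$ are pairwise disjoint.

A \emph{terminal} is a vertex of $\bigcup\cJ$ with a neighbour in some $X_j$. A \emph{gap} is a subpath $e$ of a member of $\cJ$ between two consecutive terminals. As $C$ is longest, no ear joining the ends of $e$ is longer than $e$. We say that $e$ \emph{touches} $j$ if one of its ends has a neighbour in $X_j$. Let $t_j$ be the number of gaps touching $j$. We first show:
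\begin{equation}\label{eq:touch}
\text{after omitting at most three of the indices $j$ touched by $e$, the rest satisfy }\textstyle\sum_j|V(P_j)|\le2|e|.
\end{equation}
If one end of $e$ has a neighbour in $X_j$ and the other in $X_{j'}$, where $j\ne j'$, then some ear joining them contains every $P_i$ with $i$ strictly between $j$ and $j'$. Let $j_1$ and $j_2$ be the extreme indices touched by $e$. If they are touched through different ends of $e$, one such ear proves \eqref{eq:touch}. Otherwise pick an index $j'$ touched through the other end, and use the ears for $j_1,j'$ and for $j',j_2$. In particular, \eqref{eq:touch} gives $\sum_jt_j\le5\Lambda$.

Let $p\in U_j$. All but four paths of its fan have their interior in $X_j$. Among the ends of these paths there are at least $d-4$ pairs $(x,\tilde x)$ that are consecutive on a common member of $\cJ$. Thus $t_j\ge d-4$. If $|U_j|\le2b+2$, it follows that $(d-6)|U_j|\le(2b+2)t_j$.

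Suppose now that $|U_j|>2b+2$. All but the first $b-1$ vertices of $P_j$ are strong. So Theorem~\ref{thm:amp} gives a cycle $Z$ in $H$ with $z_j\ge|U_j|/12$ vertices in $U_j$. Let $B$ be the block of $H$ containing $Z$. For $y\in V(H)$ let $\pi(y)$ be the vertex at which every path from $y$ first meets $B$. Call a gap \emph{wide} if $\pi$ is not constant on the neighbours in $H$ of its two ends. The ends of a wide gap $e$ have disjoint paths to $Z$ through $H$, so $|e|\ge z_j/2$. Let $g_j$ be the number of wide gaps touching $j$.

Fix $p\in U_j\cap V(Z)$ and one of its pairs $(x,\tilde x)$. Let $u$ be the last vertex of $B$ on the fan path to $x$. Distinct fan paths give distinct vertices $u$, unless $u=p$. Walk from $x$ towards $\tilde x$ up to the first gap $e$ that is wide, or ends in $\tilde x$, or ends in a terminal with no neighbour in $X_j$. This gap touches $j$. Suppose that it is not wide. Then $\pi$ equals $u$ on the neighbours of its ends, and there are two cases.
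\begin{itemize}
\item If $u=p$, then $e$ determines $p$. So this happens at most $t_j$ times over all $p$ and all pairs.
\item If $u\ne p$, then $e$ does not end in $\tilde x$. Hence $u\in\pi(X_j)\cap\pi(X_i)$ for some $i\ne j$. One of $X_i,X_j$ avoids $u$, and each of its components meets $P$. Therefore $u=\pi(y)$ for some $y\in V(P)\setminus V(B)$, so $u$ is an end of the path $P\cap B$. This happens for at most two pairs of $p$.
\end{itemize}
Summing over $p$ gives $(d-6)z_j\le z_jg_j+t_j$. Moreover, \eqref{eq:touch} and $z_j\le|V(P_j)|$ give $\sum_jz_jg_j\le(2+3\cdot2)\Lambda$. Altogether,
\[(d-6)\sum_j|U_j|\le 12\cdot8\Lambda+(2b+14)\cdot5\Lambda,\]
and the lemma follows since $d-6\ge d/2$.
\end{proof}

Our main tool is the following. The point is that $m$ does not depend on the length of the path.

\begin{lemma}\label{lem:reroute}
For every $\eps>0$ there is $m$ with the following property. Let $G$ be a graph, let $T\subseteq V(G)$, and let $P$ be an $n$-vertex path in $G-T$ with an end $s$. Let $U\subseteq V(P)$ be a nonempty set of vertices each of which has an $m$-fan to $T$. Then some path from $s$ to $T$, with no inner vertex in $T$, contains at least $|U|-\eps n$ vertices of $U$.
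\end{lemma}

\section{Rerouting the end of a path}\label{sec:reroute}

In this section we prove Lemma~\ref{lem:reroute}, with $6\eps$ in place of $\eps$ and with $\lambda=1/\eps$ an integer. The plan is to turn $P$ into a path that reaches $T$ together with some disjoint cycles, arranged in levels so that little passes between distant levels. We then merge the cycles into the path.

For each integer $b\ge1$, the argument below uses numbers $q$, $\sigma_j$, $K_j$ and $a=a(b)=q^2K_1$ that depend only on $b$ and $\eps$. Set $b_0=1$ and $b_{j+1}=b_j+(b_j+1)a(b_j)$. Let $M$ be large compared with all these numbers for $b\le b_\lambda$. Put $N_\lambda=M$, $N_j=b_{j+1}(N_{j+1}+1)$ and $m=N_0$.

By shortening $P$ we may assume that its other end $v$ lies in $U$. Fix an $m$-fan from $v$ to $T$. If one of its paths avoids $P-v$ we are done, so assume that none does. In particular $n>m$. Put $H=G-T$, orient $P$ from $s$ to $v$, and write $x^-$ and $x^+$ for the predecessor and successor of $x$ on $P$. The \emph{runs} of a set $S\subseteq V(P)$ are the components of $P[S]$.

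\paragraph*{Step 1: choosing a region.}
A subgraph \emph{carries} a path of the fan if it contains its interior. Choose $j$ largest such that there are a set $Z\ni v$ with $|Z|\le b_j$ and a component $D$ of $H-Z$ with the following property: $D$ carries $N_j$ paths of the fan and has at most $(1-j\eps)n$ vertices of $P$. The value $j=0$ qualifies, and $j<\lambda$. Put $b=b_j$. Each of $V(P)\cap V(D)$ and $V(P)\setminus V(D)$ has at most $b$ runs.

\paragraph*{Claim 1.} We may assume that $D$ contains at least $2\eps n$ vertices of $P$.
\begin{proof}
It suffices to find a path from $s$ to $T$ containing $V(P)\setminus(V(D)\cup\{v\})$, with no inner vertex in $T$. Consider families $\cW$ of at most $b$ disjoint subpaths of $P\cap D$, together with sets $X$ disjoint from them, where $v\in X\subseteq V(D)\cup\{v\}$. We require that each $y\in X$ is the end of a path $R_y$ from $s$ which contains $V(P)\setminus(V(D)\cup\{v\})$, has all members of $\cW$ as subpaths, and has all its other vertices in $X$. The runs of $V(P)\cap V(D)$ and $X=\{v\}$ qualify. Choose $X$ as large as possible.

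Let $u\in V(D)\setminus X$ be adjacent to $y\in X$. If $u$ is on no member of $\cW$, we can extend $R_y$ and add $u$ to $X$. Suppose that $u$ is an inner vertex of $W\in\cW$. Add $yu$ to $R_y$ and delete the edge following $u$. The new path ends with a component $W'$ of $W-u$. Its truncations show that we can remove $W'$ from $W$ and add it to $X$. Hence $u$ is an end of a member of $\cW$. Since $N_j>2b$, some fan path carried by $D$ avoids all these ends. It stays in $X$ until it reaches $T$, so some $R_y$ extends to $T$.
\end{proof}

Let $X\subseteq V(D)$ have at most $(b+1)a$ vertices. At most $b_{j+1}$ components of $D-X$ meet $P$, so one of them carries $N_{j+1}$ paths of the fan. By the choice of $j$, it contains all but fewer than $\eps n$ of the vertices of $P\cap D$. By Claim~1 only one component can have this last property. Denote it by $D(X)$, and note that $D(X')\subseteq D(X)$ when $X'\supseteq X$.

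Call a subpath of $P-v$ \emph{separable} if it avoids $D(X)$ for some $X$ with $|X|\le a$. The vertex $s$ and the runs of $V(P-v)\setminus V(D)$ are separable. Extend each of them to a maximal separable path, called an \emph{anchor}. By maximality,
\begin{equation}\label{eq:anchor}
\text{every anchor meets $D(X)$ whenever $|X|<a$.}
\end{equation}
Let $X^*$ be the union of sets witnessing that the at most $b+1$ anchors are separable. Let $H'$ be the subgraph of $H$ induced by $D(X^*)$ and $v$. It is disjoint from the anchors, and fewer than $\eps n$ vertices of $P$ lie neither in $H'$ nor in an anchor. Every vertex of $U\cap V(H')$ has an $M$-fan to $T$ whose inner vertices lie in $H'$.

\paragraph*{Step 2: a path and some cycles.}
A \emph{link} is a path in $H'$ that has its two ends and no other vertices on $P$, and is not an edge of $P$. An \emph{exit} is a vertex of $P\cap H'$ joined to $T$ by a path whose inner vertices lie in $H'-V(P)$. For $S\subseteq V(P)$ let $\partial S$ be the neighbourhood of $S$ in the graph $P$.

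Let $S_0=\{v\}$. If $S_i$ contains no exit, let $Y$ consist of $S_i$ and all vertices $z^+$ such that $z\ne v$ is linked to a vertex of $S_i$. Let $Y_\tau$ be the set of vertices that lie at most $\tau$ steps after a vertex of $Y$. Choose $\tau_i\geq 0$ least such that $S_{i+1}:=Y_{\tau_i}$ has at most $\lambda$ runs. For $\tau<\tau_i$ we have $|Y_{\tau+1}|\ge|Y_\tau|+\lambda$. Hence $|S_{i+1}\setminus S_i|\ge\lambda\tau_i$.

Every vertex linked to $S_i$ lies in $S_{i+1}\cup\partial S_{i+1}$, and so does every vertex of $\partial S_i$. On each path of the $M$-fan from $v$, consider the first vertex of $P$ outside $S_i$. These vertices show that $|S_{i+1}\setminus S_i|\ge M-2\lambda$. Thus the process stops at a set $S_r$ containing an exit, where $r\le n/(M-2\lambda)$. We put $\partial S_i=\emptyset$ for $i\notin\{0,\dots,r\}$.

The \emph{level} $\ell(x)$ of $x\in V(P)$ is the least $i$ with $x\in S_i$, or $r+1$ if there is none. All vertices of a component of $H'-V(P)$ get the least level of a neighbour of this component in $P\cap H'$. Neighbours of $T$ in $H'$ have level at least $r$, and
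\begin{equation}\label{eq:local}
\text{if $xy$ is an edge of $P\cup H'$ and $\ell(x)\le i$, then $\ell(y)\le i+1$ or $y\in\partial S_{i+1}$.}
\end{equation}

\paragraph*{Claim 2.} There is a subgraph $F$ of $P\cup H'$ whose components are a path $F_0$ from $s$ to a neighbour of $T$ and at most $r$ cycles, such that:
\begin{enumerate}
\item[(a)] $F$ misses at most $2\eps n$ vertices of $P$, and each anchor is a subpath of $F$ or is disjoint from $F$.
\item[(b)] For each $i$, only $O(\lambda)$ edges of $F$ join a level at most $i$ to a level above $i$, and at most one cycle of $F$ lies entirely in level $i$.
\item[(c)] If a path in $H'$ has no inner vertex in $F$, avoids $\partial S_{i+1}\cup\partial S_{i+2}$, and has a vertex of level at most $i$, then all its vertices have level at most $i+2$.
\end{enumerate}
\begin{proof}
A \emph{route} is a sequence $w_0=v,w_1,\dots,w_h$ of vertices of $P$ in which every step is of one of two kinds:
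\begin{itemize}
\item a \emph{slide}: $w_{g+1}=w_g^+$ and $\ell(w_{g+1})\ge\ell(w_g)$;
\item a \emph{jump}: $w_g$ is linked to $w_{g+1}^-$ and $\ell(w_{g+1})>\ell(w_g)$.
\end{itemize}
Every $x\in S_{i+1}\setminus S_i$ can be reached from $S_i$ in at most $\tau_i+1$ steps, by sliding to $x$ from the last vertex of $Y$ at or before $x$. Take a shortest route to an exit in $S_r$. Its vertices are distinct, and $h\le\sum_i(\tau_i+1)\le\eps n+r\le2\eps n$.

Fix a link for each jump, and a path from $w_h$ to $T$ witnessing that $w_h$ is an exit. These paths share no edge or inner vertex. Indeed, if the links at $w_g$ and $w_{g'}$ did, where $g<g'$, then $w_g$ would be equal or linked to $w_{g'+1}^-$, and the route could be shortened. If the link at $w_g$ shared an inner vertex with the last path, then $w_g$ would be an earlier exit.

Delete from $P$ the edges $w_g^-w_g$ for $g\ge1$, and \emph{drop} every vertex at which a slide starts. Add the chosen links, and the path from $w_h$ without its vertex in $T$. Call the result $F$. Each retained vertex of $P$ gains as many edges as it loses, except that $v$ gains one more and the edge into $T$ is omitted. So $F$ consists of the required path and some cycles. Each cycle contains a link, and at most one jump starts in each level. No link ends in an anchor, so an anchor is either untouched or dropped entirely. This proves (a) and the statements about cycles.

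At most $2\lambda$ edges of $P$ leave $S_i$. If another edge of $F$ goes from a level at most $i$ to a vertex $y$ of higher level, then $y\in V(P)$ is an end of an added path. By \eqref{eq:local}, either $y\in\partial S_{i+1}$ or $\ell(y)=i+1$. In the second case $y=w_h$, or $y$ is an end of the link of the unique jump leaving or entering level $i+1$, or $\ell(y^+)\ne\ell(y)$. These are $O(\lambda)$ vertices in total, which proves (b).

For (c), observe that two linked dropped vertices have the same level. Indeed, if $w_g$ and $w_{g'}$ were such vertices with $\ell(w_g)<\ell(w_{g'})$, we could jump from $w_g$ to $w_{g'+1}$. Now follow the given path away from a vertex of level at most $i$. By \eqref{eq:local}, the next vertex of $P$ has level at most $i+1$. All inner vertices on $P$ are dropped, and no edge of $P$ on our path leaves $S_{i+1}$. So all inner vertices have level at most $i+1$, and the last vertex has level at most $i+2$ by \eqref{eq:local}.
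\end{proof}

\paragraph*{Step 3: planning the merges.}
If a union $A$ of components of $F$ has least level $\alpha$ and largest level $\beta$, its \emph{span} is the interval $[\alpha-2,\beta+2]$. A component is \emph{special} if it contains an anchor or its span contains $r$. In particular $F_0$ is special. By Claim~2 we can fix $q=O(\lambda+b)$ so that there are at most $q$ special components, every integer lies in the spans of at most $q$ components, and each edge count in (b) is at most $q$.

We maintain a partition of the components into \emph{groups}, each of them \emph{active} or \emph{discarded}. Initially each component is an active group. A group is special if it contains a special component. An active non-special group is \emph{minimal} if its span does not properly contain the span of another such group. A path in $H'$ is \emph{free} if it has an end in an active group and no inner vertex in an active group.

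Put $\sigma_1=4\lambda$. Given $\sigma_j$, let $K_j$ be large in terms of $q,\sigma_j,\eps$, as required in Step~4, and put
\[\zeta_j=2\sigma_j+3q(K_j+2\sigma_j),\qquad\sigma_{j+1}=\sigma_j+q\zeta_j.\]
We perform rounds $j=1,\dots,q$ (the index $j$ of Step~1 is no longer needed). In round $j$ we repeat the following operation as long as possible.
\begin{quote}
Choose a minimal group $A$, another active group $B$, and $K_j$ disjoint free $A$-$B$-paths all of whose vertices have levels in the intersection $J$ of the spans of $A$ and $B$. Unite $A$ and $B$, and record a \emph{planned merge} with \emph{window} $J$ and with these paths as its \emph{bundle}.
\end{quote}
We end the round by discarding all minimal groups simultaneously.

Only groups with intersecting spans are united. So every integer always lies in the spans of at most $q$ groups, and it lies in at most $q$ windows. If $A$ is minimal, then at most $3q$ active groups have a span meeting that of $A$, since each of them is special or has an endpoint of the span of $A$ in its span.

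\paragraph*{Claim 3.} The following hold.
\begin{enumerate}
\item[(a)] In round $j$, for each $i$ there is a set $\Sigma_i$ of at most $\sigma_j$ vertices such that every free path avoiding $\Sigma_i$ and having a vertex of level at most $i$ stays in the levels at most $i+2$.
\item[(b)] Each group $A$ discarded in round $j$ can be separated in $H'$, by a set $Z_A$ of at most $\zeta_j$ vertices, from the neighbours of $T$ and from all other groups active in that round.
\item[(c)] After round $q$, all active groups are special.
\end{enumerate}
\begin{proof}
We prove (a) and (b) by induction on $j$. Let $\Sigma_i$ be the union of $\partial S_{i+1}\cup\partial S_{i+2}$ and the sets $Z_A$ of the previously discarded groups whose span contains $i$. A free path avoiding $\Sigma_i$ avoids these groups. Every other discarded group lies entirely below level $i$ or entirely above level $i+2$. Cut the path at its vertices in discarded groups and apply Claim~2(c) to the pieces. This proves (a). Using $\Sigma_{\alpha-3}$ and $\Sigma_\beta$, we deduce that
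\begin{equation}\label{eq:leak}
\text{some $2\sigma_j$ vertices meet all free paths that visit both $[\alpha,\beta]$ and a level outside $[\alpha-2,\beta+2]$.}
\end{equation}

For (b), take disjoint free paths from $A$ to the other active groups or to neighbours of $T$. By \eqref{eq:leak}, all but $2\sigma_j$ of them stay within the span of $A$. This span lies below $r$, so these paths end in at most $3q$ active groups $B$. For each $B$, at most $2\sigma_j$ of them leave the span of $B$, and fewer than $K_j$ do not. Menger's theorem now gives (b).

For (c), let $A$ be a non-special group that is active after round $j$, or is a union of such groups. Its span contains the span of a group discarded in round $j$. By induction, some integer in the span of $A$ lies in the spans of $j$ discarded groups. For $j=q$ this is impossible.
\end{proof}

Finally, as long as two active groups are joined by $K_1$ disjoint paths in $D$ with no inner vertex in an active group, we unite them. We record a \emph{final} planned merge with this bundle, whose window consists of all levels. There are at most $q$ final merges. Let $F^*$ be the resulting group containing $F_0$.

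\paragraph*{Claim 4.} $F^*$ contains all but at most $5\eps n+1$ vertices of $U$.
\begin{proof}
By Menger's theorem there is a set $X\subseteq V(D)$ with $|X|<q^2K_1=a$ such that each component of $D-X$ meets at most one active group. Every anchor contained in $F$ lies in an active group, and it meets $D(X)$ by \eqref{eq:anchor}. Since $F_0$ contains an anchor, all these anchors lie in $F^*$, and $D(X)$ meets no other active group. Hence the other active groups contain at most $\eps n+1$ vertices of $P$.

If $A$ is discarded, then each vertex of $U\cap V(H')$ in $A$ belongs to $Z_A$, because it has an $M$-fan to $T$. This accounts for at most $r\zeta_q\le\eps n$ vertices in total. The discarded groups contain no anchor vertices, so they contain fewer than $\eps n$ vertices of $P$ outside $H'$. Now add the $2\eps n$ vertices from Claim~2(a).
\end{proof}

\paragraph*{Step 4: performing the merges.}
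We keep only the planned merges that build $F^*$, and perform them in order. Each level lies in at most $2q$ windows. Moreover, each window $J$ meets the windows of at most $4q$ merges among the current and later ones. Indeed, for a non-final merge at most $3q$ active groups have spans meeting $J$, and every later non-final merge whose window meets $J$ decreases their number.

We maintain a \emph{system}, initially $F^*$, consisting of a path with the same ends as $F_0$ and some disjoint cycles. A \emph{switch} takes two disjoint \emph{connectors} between two components of the system, that is, paths meeting the system only in their ends. It removes from each of the two components the open arc between the ends of the connectors, and adds the connectors. This unites the two components. Each component of the system thus descends from a union of current groups.

We realize each planned merge, with window $J$, by at most $3q$ switches with the following properties, where $\theta=\eps/(24q^2)$.
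\begin{enumerate}
\item[(i)] The connectors are subpaths of paths in the bundle.
\item[(ii)] All removed vertices of $F^*$ have level in $J$.
\item[(iii)] For each of the following sets, the switch removes at most a $\theta$-fraction of its members with level in $J$: the set $V(P)\cap V(F^*)$, and the set of ends of the paths of the current bundle or of any one later bundle.
\end{enumerate}
Every level lies in the windows of at most $6q^2$ switches. So at most $\eps n/4$ vertices of $P\cap F^*$ are ever removed, and at least half of the paths of each bundle keep both ends until its merge is complete. Together with Claim~4, this proves the lemma.

It remains to find a switch. Consider a merge of $A$ and $B$ from round $j$, with window $J=[\alpha,\beta]$. Suppose that the components $Z_1$ and $Z_2$ descending from $A$ and $B$ are still distinct. At most $3q$ components of the system meet the levels in $J$. Each surviving path of the bundle contains a connector from $Z_1$ to another component. So at least $K_j/(6q)$ disjoint connectors join $Z_1$ to the same component $Z_3$.

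Call a subpath of the system \emph{clean} if all its vertices in $F^*$ have level in $J$. We claim that the vertices of $Z_1\cup Z_3$ with level in $J$ are covered by at most $p=400q^2+8\sigma_j$ clean paths. A component with at most one vertex in $F^*$ is covered by one clean path in this sense, so we may disregard it. A \emph{stretch} is a subpath of the system, other than an edge of $F$, whose ends lie in $F^*$ and whose inner vertices do not. Stretches are free paths in round $j$.

Delete the at most $2q$ edges of $F$ with exactly one end in the levels $J$. Delete also the edges and inner vertices of each stretch that has a vertex in these levels and an end outside them. By \eqref{eq:leak}, at most $4\sigma_j$ such stretches have an end outside $[\alpha-2,\beta+2]$. Each of the others has an end in one of the four levels next to $J$, and this end is an end of an earlier connector. There are at most $4\cdot6q^2\cdot4\cdot2$ of those. The interiors of the deleted stretches are clean. Every remaining piece that meets the levels $J$ is clean too, after opening it if it is a cycle. This proves the claim. For a final merge the claim is trivial, and we take $j=1$.

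Consequently, two clean paths $Q\subseteq Z_1$ and $Q'\subseteq Z_3$ are joined by at least $K_j/(6qp^2)$ of our connectors. At most $4q+1$ sets in (iii) have members with level in $J$. For each of them, distribute weight $1$ evenly over these members. Greedily cut each of $Q$ and $Q'$ into $O(q/\theta)$ subpaths, each of which is a single vertex or has weight at most $\theta/2$. If $K_j$ is large enough, two connectors join the same two subpaths. The switch along them satisfies (i)--(iii). This completes the proof of Lemma~\ref{lem:reroute}.\qed

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eta=\eps/2\le1/4$. Let $G$ be the graph, and put $\gamma=|C|/k>1$ and $H=G-V(C)$. Every vertex of $H$ has a $k$-fan to $C$. Apply Lemma~\ref{lem:spread} with $b=4$, $d=k-1$, and $\cJ$ consisting of one spanning path of $C$. For $k\ge13$ this gives:
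\begin{equation}\label{eq:crude}
\text{every path in $H$ has at most $1000\gamma$ vertices.}
\end{equation}

Suppose that a path or cycle with at least $|C|$ vertices meets $C$ in $t<(1-2\eta)k$ vertices. It has at most $t+1$ segments in $H$. The $t$ common vertices and the segments with fewer than $(1+\eta)\gamma-1$ vertices account for at most $(t+1)(1+\eta)\gamma\le(1-\eta/2)|C|$ vertices. By \eqref{eq:crude}, $H$ therefore contains at least $\eta k/2000$ disjoint paths with exactly
\[n_0=\lceil(1+\eta)\gamma\rceil-1\]
vertices each. Note that $\eta\gamma\le n_0\le2\gamma$. We use these paths to construct a cycle longer than $C$.

Choose $\beta>0$ small in terms of $\eta$, and then $K$ large in terms of $\eta$ and $\beta$. Put $\delta=\eta/(100K)$, and let $m$ be given by Lemma~\ref{lem:reroute} for the error $\delta/8000$. Finally let $k$ be large. By \eqref{eq:crude}, each application of Lemma~\ref{lem:reroute} to a path in $H$ loses at most $\delta\gamma/8$ vertices of $U$.

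Let $R$ and $R'$ be two of our paths. A vertex $x\in V(R)$ is \emph{tied} to $R'$ if $H$ contains $m$ paths from $x$ to $R'$ that are disjoint except for $x$ and their ends in $R'$. Write $R\to R'$ if more than $\delta\gamma$ vertices of $R$ are tied to $R'$.

\paragraph*{Claim 1.} There are $K$ of our paths with no arrow between any two of them.
\begin{proof}
Otherwise Ramsey's theorem gives an arbitrarily long sequence of our paths in which each has an arrow to all later ones. Call the last $\lceil4m/\delta\rceil$ of them \emph{hosts}, and the others \emph{guests}. A vertex of a guest is \emph{rich} if it is tied to at least $m$ hosts. Since $n_0\le2\gamma$, double counting shows that each guest has at least $\delta\gamma/2$ rich vertices.

A rich vertex $x$ has an $m$-fan in $H$ to the union of any $m$ guests not containing it. Indeed, let $Z\not\ni x$ have fewer than $m$ vertices. Then $Z$ avoids one of these guests, and it avoids a host to which $x$ is tied. Both $x$ and some vertex of this guest are tied to the host, so they are connected in $H-Z$.

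Start with one guest as the current path, and call the other guests \emph{fresh}. Apply Lemma~\ref{lem:reroute} in $H$ to the current path, with $U$ its set of rich vertices and $T$ the vertex set of the fresh guests. The resulting path ends on a fresh guest. Continue it along that guest in the direction containing more rich vertices, and declare this guest no longer fresh. The number of rich vertices on the current path has grown by at least $\delta\gamma/4-\delta\gamma/8$. After $\lceil8000/\delta\rceil$ repetitions we contradict \eqref{eq:crude}.
\end{proof}

Fix these $K$ paths. For each such path $R$, let $U_R$ be the set of its vertices that are tied to none of the other $K-1$ paths. Then $|U_R|\ge n_0-\eta\gamma/100$.

\paragraph*{Claim 2.} There are pairwise disjoint subgraphs $H_R\supseteq R$ of $H$ such that every $x\in U_R$ has a $(k-Km)$-fan to $C$ with inner vertices in $H_R$.
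\begin{proof}
Subdivide every edge of $H$ once. By Menger's theorem, $x\in U_R$ is separated from the other $K-1$ paths by fewer than $Km$ vertices, none of which is $x$ or lies on those paths. Let $Y_x$ be the component of $x$ after deleting these vertices, and let $X_x$ be a core of $(\{x\},Y_x)$. By Lemma~\ref{lem:core}, cores belonging to different paths are disjoint. Let $H_R$ be induced by $V(R)$ and the original vertices in the sets $X_x$ with $x\in U_R$. At most $Km$ paths of a $k$-fan from $x$ to $C$ meet $N(X_x)$, and the others have their inner vertices in $X_x$.
\end{proof}

Partition $C$ into subpaths, called \emph{cells}, each with $\lceil\beta\gamma\rceil$ vertices except for possibly one smaller cell. Every cell has length less than $\beta\gamma$. Put $k'=\lfloor(1-\eta/10)k\rfloor$.

\paragraph*{Claim 3.} For each $R$ there is a set $\mathcal A_R$ of $k'$ cells, and for each $I\in\mathcal A_R$ a set $\mathcal B_R(I)$ of $k'$ cells, with the following property. For every $J\in\mathcal B_R(I)$, some ear with interior in $H_R$ joins $I$ to $J$ and has length at least $(1+0.9\eta)\gamma$.
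\begin{proof}
Let $\cJ$ be any family of at most $k'$ cells. Apply Lemma~\ref{lem:spread} to $R$ with $b=\lceil400/\eta\rceil$, $d=\lceil\eta k/20\rceil$ and $\Lambda\le k\beta\gamma$. If $\beta\gamma>1$ and $\beta$ is small enough, it shows that at most $3\eta\gamma/100$ vertices of $R$ have a $(|\cJ|+d)$-fan to $\bigcup\cJ$. If $\beta\gamma\le1$, the cells are single vertices and there is no such vertex at all. By Claim~2, every other vertex of $U_R$ has an $m$-fan through $H_R$ to the cells outside $\cJ$.

Now let $Q$ be a path in $H_R$ with a specified end, containing at least $n_0-\eta\gamma/20$ vertices of $U_R$. Apply Lemma~\ref{lem:reroute} in the subgraph of $G$ induced by $H_R$ and the cells outside $\cJ$, with $T$ the vertex set of these cells. We obtain a path through $H_R$ from the specified end to a cell outside $\cJ$. It contains at most $4\eta\gamma/100$ fewer vertices of $U_R$ than $Q$.

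Use this repeatedly for $Q=R$, each time adding the cell just reached to $\cJ$. This gives $\mathcal A_R$, and for each $I\in\mathcal A_R$ a path $Q_I$ in $H_R$ with an end adjacent to $I$. Use it again for $Q_I$, keeping this end fixed and starting with $\cJ=\{I\}$. This gives $\mathcal B_R(I)$. Each resulting ear has at least $n_0-0.09\eta\gamma$ inner vertices, and so has the stated length.
\end{proof}

Orient $C$. A \emph{slot} is an ordered pair $(I,I')$ of distinct cells such that the first vertex of $I'$ comes at most $(1+\eta/4)\gamma$ steps after the first vertex of $I$. Its \emph{arc} runs from the first vertex of $I$ to the last vertex of $I'$, and has length less than $(1+0.9\eta)\gamma$. There are $O(k)$ slots, and the arc of each meets the arcs of $O(1)$ others. Here and below, implied constants depend only on $\eta$ and $\beta$. Considering consecutive cells shows that any set of $k'$ cells contains at least $k'-k/(1+\eta/4)\ge\eta k/20$ slots.

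Say that $R$ \emph{supports} a quadruple of slots
\[(I_1,I_1'),\quad(I_2,I_2'),\quad(J_1,J_2),\quad(J_1',J_2')\]
if for $i=1,2$ we have $I_i,I_i'\in\mathcal A_R$, $J_1,J_2\in\mathcal B_R(I_i)$ and $J_1',J_2'\in\mathcal B_R(I_i')$. There are at least $(\eta k/20)^3$ ways to choose a slot $(I,I')$ in $\mathcal A_R$, a slot in $\mathcal B_R(I)$ and a slot in $\mathcal B_R(I')$. By the Cauchy--Schwarz inequality, $R$ supports $\Omega(k^4)$ quadruples. Only $O(k^3)$ of them contain two slots with intersecting arcs. There are $O(k^4)$ quadruples in all. Hence, if $K$ is large enough, four of the paths support a common quadruple with pairwise disjoint arcs.

Choose a matching of $\{I_1,I_2\}$ to $\{J_1,J_2\}$ and a matching of $\{I_1',I_2'\}$ to $\{J_1',J_2'\}$. By Claim~3 we can realize the four matched pairs by ears, using a different subgraph $H_R$ for each. These ears are disjoint. In each slot, delete the open subpath of its arc between the two ends of ears. What remains of $C$ consists of four paths. Together with the ears they form a $2$-regular graph with more than $|C|$ edges, since every ear is longer than every deleted subpath.

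Choose the two matchings so that this graph has as few cycles as possible. The two ears of one matching then lie on a common cycle, since otherwise changing that matching would unite two cycles. Suppose that the two matchings lie on different cycles. Then each of the four paths of $C$ joins two primed cells or two unprimed cells. Following the orientation of $C$, each path ends in the first cell of a slot, and $J_1'$ is the only primed first cell. So the three paths starting in $I_1'$, $I_2'$ and $J_2'$ would all end in $J_1'$, which is absurd. Hence we have a single cycle longer than $C$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A longest path has at least as many vertices as a longest cycle, so the first two statements follow from Theorem~\ref{thm:main}. For the third, add a vertex adjacent to all others. The new graph is $(k+1)$-connected, and each longest path of the old graph extends through the new vertex to a longest cycle. Hence two longest paths share at least $(1-o(1))(k+1)-1$ vertices.
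\end{proof}

\end{document}
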